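\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\DeclareMathOperator{\dens}{dens}
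\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\pk}{pk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title[Overcomplete sets beyond density $\omega_1$]{Overcomplete sets in Banach spaces\\ of density larger than $\omega_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Overcomplete set, Asplund space, covering by hyperplanes, small diagonal, $\Delta$-function}
\subjclass[2020]{46B26, 03E35 (primary), and 46B20, 54A35, 54D30 (secondary).}

\begin{abstract} We prove that the existence of a Banach space of density larger than $\omega_1$ with an overcomplete set is independent of ZFC. The consistent example is an isometric predual of $\ell_1(\omega_2)$. It cannot be covered by $\omega_1$ hyperplanes and its dual ball is a non-metrisable compact space with a small diagonal; this answers questions of Koszmider, of G\l odkowski and Koszmider, and of Hu\v{s}ek. In ZFC, we show that an Asplund space with an overcomplete set has density at most $\min\{\cc,\omega_2\}$, so that the example has the largest possible density in its class. For arbitrary Banach spaces we obtain the bound $\cc$, with the possible exception of densities of cofinality $\omega_1$ below $2^{\omega_1}$.
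\end{abstract}
\maketitle

\section{Introduction}
In 1958 Klee \cite{Klee} showed that every separable Banach space carries a curve that meets each hyperplane in a finite set. If $(z_n)_{n<\omega}$ is a normalised, linearly dense sequence, one takes
$$g(t):=\sum_{n=0}^\infty t^nz_n\qquad (0\leq t\leq 1/2);$$
the composition of $g$ with a non-zero functional is a non-zero analytic function, hence it has finitely many zeros. In particular, all infinite subsets of the curve are linearly dense. Russo and Somaglia \cite{RS} proposed the following version of this property for spaces of arbitrary density.

\begin{definition} Let $X$ be a Banach space and $\kappa:=\dens X$. A set $S\subseteq X$ of cardinality $\kappa$ is \emph{overcomplete} if all its subsets of cardinality $\kappa$ are linearly dense in $X$.
\end{definition}

Their main result, \cite[Theorem A]{RS}, locates a threshold in the class of weakly Lindel\"of determined (WLD) spaces: under CH, those of density $\omega_1$ have overcomplete sets, while those of density at least $\omega_2$ never do. Koszmider \cite{Kos} removed CH from the first assertion. Some assumption on the space is needed there, as $\ell_1(\omega_1)$ has no overcomplete set, \cite{RS}.

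The present paper is concerned with the second assertion, which is known to hold far beyond WLD spaces. A Banach space $X$ of density $\kappa\geq\omega_2$ has no overcomplete set if it has a fundamental biorthogonal system, or if $\cf\kappa>\cc$, \cite{RS}. When $\cf\kappa>\omega_1$, the same is true if $X$ contains $\ell_1(\omega_1)$, if $X^*$ contains a non-separable WLD space, if $X$ is a non-reflexive Grothendieck space, or if $X=C(K)$ with $K$ scattered, \cite{Kos}. G\l odkowski and Koszmider \cite{GK} proved that, under PFA and in some other models, the assumption $\cf\kappa>\omega_1$ suffices by itself. It was left open whether ZFC excludes overcomplete sets in all densities larger than $\omega_1$ (see \cite[Question 39]{Kos} and the introduction of \cite{GK}).

This question is tied to two others. It is asked in \cite[Question 5(1)]{GK} whether ZFC proves that every non-separable Banach space is a union of $\omega_1$ hyperplanes; a space of density $\omega_2$ with an overcomplete set would be a counterexample. In turn, it is shown in \cite{GK} that the dual ball of any counterexample has a small diagonal. Whether every compact space with a small diagonal is metrisable is a problem that goes back to Hu\v{s}ek \cite{Husek} (see also \cite{DH,Gru}); the answer is positive under CH \cite{JSz} and under PFA \cite{DP}. Our main result shows that none of the three questions has a positive answer in ZFC.

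\begin{theoremA} It is relatively consistent with {\rm ZFC} that $\cc=\omega_2$ and there is a Banach space $X$ of density $\omega_2$, with $X^*$ isometric to $\ell_1(\omega_2)$, such that:
\begin{enumerate}[\rm (i)]
\item $X$ contains a dense overcomplete set;
\item $X$ is not a union of $\omega_1$ hyperplanes;
\item $(B_{X^*},w^*)$ is a non-metrisable compact space with a small diagonal.
\end{enumerate}
\end{theoremA}

In Section \ref{S: existence} we derive Theorem A from the existence of a certain triangular $\omega_2\times\omega_2$ matrix, which is then added by a ccc forcing in Section \ref{S: forcing}. The forcing draws on two earlier methods. Banach spaces, and in particular preduals of $\ell_1(\omega_1)$, were built from finite-dimensional conditions by Lopez-Abad and Todorcevic \cite{LT}. The use of a $\Delta$-function to secure the countable chain condition on $\omega_2$ is due to Baumgartner and Shelah \cite{BS}, and our amalgamation is a linear analogue of the one devised for scattered compacta by Rabus \cite{Rabus} and by Juh\'asz and Soukup \cite{JSo} (see also \cite{BK}). By Koszmider's result quoted above, scattered compacta cannot give the example. The additional ingredient here is that the entries off the diagonal are bounded by $1$, while the diagonal entries may be arbitrarily large. This allows countably many vectors to separate $\omega_1$ functionals without norming them.\smallskip

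The space in Theorem A is an Asplund space. In Section \ref{S: non-existence} we prove, in ZFC, that no Asplund space of larger density has an overcomplete set. We also give a bound for arbitrary Banach spaces, which covers the singular densities of small cofinality.

\begin{theoremB} Let $X$ be a Banach space of density $\kappa$ that contains an overcomplete set. Then:
\begin{enumerate}[\rm (i)]
\item either $\kappa\leq\cc$, or $\cf\kappa=\omega_1$ and $\kappa<2^{\omega_1}$;
\item if $(B_{X^*},w^*)$ is fragmentable, in particular if $X$ is Asplund or has a G\^ateaux smooth norm, then $\kappa\leq\min\{\cc,\omega_2\}$.
\end{enumerate}
\end{theoremB}

Thus, under CH, no Banach space of density $\omega_\omega$ has an overcomplete set, which answers \cite[Problem 1.2(ii)]{RS}. Under GCH, (i) reads $\kappa\leq\omega_1$. Together with Theorem A, this settles the status of \cite[Theorem A(ii)]{RS} with no assumption on the space.

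\begin{corollary} The statement `no Banach space of density at least $\omega_2$ contains an overcomplete set' follows from {\rm GCH} and is independent of {\rm ZFC}.
\end{corollary}

The statement also follows from PFA: in that case $\cc=2^{\omega_1}=\omega_2$, so Theorem B leaves only the density $\omega_2$, which is excluded in \cite{GK}. Outside the class in Theorem B(ii), we do not know whether our bounds are optimal.

\begin{problem} Is it consistent that some Banach space of density at least $\omega_3$ has an overcomplete set? Does ZFC prove that $\kappa\leq\cc$ in Theorem B(i)?
\end{problem}

\section{Preliminaries}
Banach spaces are real, compact spaces are Hausdorff, and a \emph{hyperplane} is the kernel of a non-zero bounded functional. By the Hahn--Banach theorem, a set $S\subseteq X$ with $|S|=\dens X$ is overcomplete if and only if each hyperplane contains fewer than $|S|$ points of $S$. The dual ball $B_{X^*}$ always carries the weak$^*$ topology and $A^\perp\subseteq X^*$ is the annihilator of $A\subseteq X$. We say that $A\subseteq X$ \emph{detects} a set $W\subseteq X^*$ if $W\cap A^\perp=\emptyset$. For set theory and forcing we refer to \cite{Jech}; an ordinal is identified with the set of its predecessors.\smallskip

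A compact space $K$ has a \emph{small diagonal} if every uncountable subset of $K^2$ that misses the diagonal has an uncountable subset whose closure misses the diagonal. It is \emph{countably tight} if every point in the closure of a set $A\subseteq K$ is in the closure of a countable subset of $A$. By a classical theorem of Arhangel'ski\u{\i}, a compact space that is not countably tight contains a free sequence of length $\omega_1$. Hence, the results of \cite{JSz} on convergent free sequences yield the following.

\begin{theorem}[Juh\'asz and Szentmikl\'ossy, \cite{JSz}]\label{T: JS} Let $K$ be a compact space.
\begin{enumerate}[\rm (i)]
\item If $K$ is not countably tight, it contains a convergent injective $\omega_1$-sequence.
\item {\rm (CH)} If $K$ has a small diagonal, it is metrisable.
\end{enumerate}
\end{theorem}

A compact space $K$ is \emph{fragmentable} if there is a metric $\rho$ on the set $K$ such that every non-empty subset of $K$ has non-empty relatively open subsets of arbitrarily small $\rho$-diameter. A Banach space $X$ is Asplund if and only if $X^*$ has the Radon--Nikod\'ym property, if and only if the norm of $X^*$ fragments $B_{X^*}$. The dual ball is also fragmentable when $X$ has a G\^ateaux smooth norm, \cite{Rib}. We refer to \cite{Fabian} for these notions.\smallskip

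Finally, a \emph{$\Delta$-function} is a map $f\colon[\omega_2]^2\to[\omega_2]^{\leq\omega}$, with $f\{\alpha,\beta\}\subseteq\min\{\alpha,\beta\}$, that has the following property. Every uncountable family of finite subsets of $\omega_2$ contains distinct sets $D_0$, $D_1$ such that, for all $\alpha\in D_0\setminus D_1$, $\beta\in D_1\setminus D_0$, and $\tau\in D_0\cap D_1$:
\begin{enumerate}
\item[($\Delta$1)] if $\tau<\min\{\alpha,\beta\}$, then $\tau\in f\{\alpha,\beta\}$;
\item[($\Delta$2)] if $\tau<\beta$, then $f\{\alpha,\tau\}\subseteq f\{\alpha,\beta\}$;
\item[($\Delta$3)] if $\tau<\alpha$, then $f\{\beta,\tau\}\subseteq f\{\alpha,\beta\}$.
\end{enumerate}

\begin{theorem}[Baumgartner and Shelah, \cite{BS}]\label{T: BS} It is relatively consistent with {\rm ZFC} that {\rm CH} holds and there exists a $\Delta$-function.
\end{theorem}

Todorcevic later obtained a $\Delta$-function from $\square_{\omega_1}$ (see \cite[Section 7.4]{Tod}), so there is one in the constructible universe.

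\section{Existence results}\label{S: existence}
The space in Theorem A will be the closed linear span of a family of the following type. The norm of a bounded function is its supremum norm, unless otherwise indicated.

\begin{definition}\label{D: admissible} A family $(x_\alpha)_{\alpha<\omega_2}$ in $\ell_\infty(\omega_2)$ is \emph{admissible} if:
\begin{enumerate}[\rm (a)]
\item $x_\alpha(\alpha)\neq0$, $x_\alpha(\gamma)=0$ for $\gamma>\alpha$, and $|x_\alpha(\gamma)|\leq1$ for $\gamma<\alpha$;
\item every finite subset of $\omega_2$ is contained in a finite set $D\subseteq\omega_2$ such that
$$|x(\gamma)|\leq\tfrac12\|x\|\qquad\text{for all } x\in\spn\{x_\alpha\}_{\alpha\in D}\text{ and }\gamma\in\omega_2\setminus D;$$
\item for every $\delta<\omega_2$, every finite $E\subseteq\delta$, and every $\sigma\colon E\to\{-1,1\}$, there is $n<\omega$ with $x_{\delta+n}\res E=\sigma$.
\end{enumerate}
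\end{definition}

\begin{theorem}\label{T: forcing} If there exists a $\Delta$-function, then some ccc forcing of cardinality $\omega_2$ adds an admissible family.
\end{theorem}

We postpone the proof to Section \ref{S: forcing} and first draw the consequences. Condition (b) identifies the dual space, while (a) and (c) provide the separation property.

\begin{proposition}\label{P: space} Let $(x_\alpha)_{\alpha<\omega_2}$ be admissible and $X:=\overline{\spn}\{x_\alpha\}_{\alpha<\omega_2}\subseteq\ell_\infty(\omega_2)$. Then:
\begin{enumerate}[\rm (i)]
\item the natural map $J\colon\ell_1(\omega_2)\to X^*$ is a surjective isometry;
\item $\dens X=\omega_2$;
\item every $W\subseteq X^*\setminus\{0\}$ with $|W|\leq\omega_1$ is detected by a countable subset of $X$.
\end{enumerate}
\end{proposition}

\begin{proof} (i) Clearly $\|J\|\leq1$. Let $u\in\ell_1(\omega_2)$ be finitely supported and let $D$ be a set as in (b) that contains its support. The restriction map $\spn\{x_\alpha\}_{\alpha\in D}\to\ell_\infty(D)$ is onto, by (a), and isometric, by (b). So there is $x\in B_X$ that agrees on $D$ with the sign of $u$, whence $\|Ju\|=\|u\|_1$. It follows that $J$ is an isometry; in particular, its range is closed.

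Given $\p\in X^*$, extend it to a functional on $\ell_\infty(\omega_2)$ with the same norm. The extension decomposes as $u+s$, where $u\in\ell_1(\omega_2)$, $s$ vanishes on $c_0(\omega_2)$, and $\|u\|_1+\|s\|=\|\p\|$. By (b) and continuity, $\dist(x,c_0(\omega_2))\leq\frac12\|x\|$ for every $x\in X$. Therefore
$$\|\p-Ju\|=\|s\res X\|\leq\tfrac12\|s\|\leq\tfrac12\|\p\|.$$
By Riesz' lemma, the range of $J$ cannot be a proper subspace of $X^*$.

(ii) Evidently $\dens X\leq\omega_2$. A subset of $X$ of cardinality at most $\omega_1$ is contained in $\overline{\spn}\{x_\alpha\}_{\alpha<\delta}$, for some $\delta<\omega_2$. All vectors in this subspace vanish at $\delta$, while $x_\delta$ does not; hence the subset is not dense.

(iii) By (i), we may regard $W$ as a subset of $\ell_1(\omega_2)\setminus\{0\}$. Choose $\delta<\omega_2$ that contains the (countable) supports of all its elements. Given $u\in W$, take a finite subset $E$ of its support with $\sum_{\gamma\in E}|u(\gamma)|>\frac12\|u\|_1$. By (c), there is $n<\omega$ such that $x_{\delta+n}$ agrees on $E$ with the sign of $u$. Since $|x_{\delta+n}(\gamma)|\leq 1$ for all $\gamma<\delta$, we get
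$$\langle u,x_{\delta+n}\rangle\geq\sum_{\gamma\in E}|u(\gamma)|-\sum_{\gamma\in\delta\setminus E}|u(\gamma)|>0.$$
Thus $\{x_{\delta+n}\}_{n<\omega}$ detects $W$.
\end{proof}

The passage from Proposition \ref{P: space} to an overcomplete set combines Klee's curve with the transfinite induction of \cite[Theorem 3.1]{RS}, carried out one cardinal higher.

\begin{proof}[Proof of Theorem A] Start from a model of CH with a $\Delta$-function (Theorem \ref{T: BS}) and force as in Theorem \ref{T: forcing}. The forcing is ccc and of cardinality $\omega_2$, and $\omega_2^\omega=\omega_2$ in the ground model. So cardinals are preserved and $\cc\leq\omega_2$ in the extension, where we work from now on. Let $X$ be the space of Proposition \ref{P: space}.

We begin with (iii). As $X$ is not separable, $B_{X^*}$ is not metrisable. Let $(\p_i,\psi_i)_{i<\omega_1}$ be pairs in $B_{X^*}$ with $\p_i\neq\psi_i$. Some countable set detects $\{\p_i-\psi_i\}_{i<\omega_1}$; hence there are $x\in X$ and $\e>0$ such that uncountably many of the pairs belong to
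$$\{(\p,\psi)\in B_{X^*}\times B_{X^*}\colon|\langle\p-\psi,x\rangle|\geq\e\}.$$
This set is closed and misses the diagonal, which proves (iii). By Theorem \ref{T: JS}(ii), CH fails, so $\cc=\omega_2$.

Next, we show that no non-empty open set $U\subseteq X$ is covered by $\omega_1$ hyperplanes; this contains (ii). Let $W\subseteq X^*\setminus\{0\}$ have cardinality at most $\omega_1$ and let $\{z_n\}_{n\geq1}$ be a set of unit vectors that detects $W$. Pick $z_0\in U$ and set $g(t):=\sum_{n=0}^\infty t^nz_n$, for $|t|<1$. For each $\p\in W$, the analytic function $t\mapsto\langle\p,g(t)\rangle$ has a non-zero Taylor coefficient, so it has countably many zeros. Since $g(t)\in U$ for all small $t$ and $\cc>\omega_1$, there is $t$ such that $g(t)\in U$ and $\langle\p,g(t)\rangle\neq0$ for all $\p\in W$.

Finally, $|X^*|=|\ell_1(\omega_2)|=\cc^\omega=\omega_2$. Enumerate the hyperplanes of $X$ as $(H_\alpha)_{\alpha<\omega_2}$ and let $(U_\beta)_{\beta<\omega_2}$ be a base of non-empty open sets for $X$. By the previous paragraph, we can choose
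$$y_\beta\in U_\beta\setminus\bigcup_{\alpha<\beta}H_\alpha\qquad(\beta<\omega_2).$$
The set $S:=\{y_\beta\}_{\beta<\omega_2}$ is dense in $X$, hence $|S|=\omega_2$. Moreover, $S\cap H_\alpha\subseteq\{y_\beta\}_{\beta\leq\alpha}$ has cardinality at most $\omega_1$, for every $\alpha<\omega_2$. Thus $S$ is overcomplete and (i) is proved.
\end{proof}

\begin{remark} An admissible family remains admissible in every extension that preserves cardinals, since it is enough to check (b) for rational linear combinations. Starting from the constructible universe and forcing ${\rm MA}+\cc=\omega_2$ after the family has been added, we see that the conclusion of Theorem A is also consistent with Martin's axiom. Hence, PFA cannot be weakened to ${\rm MA}+\cc=\omega_2$ in the results of \cite{DP,GK} quoted in the introduction.
\end{remark}

\section{Forcing an admissible family}\label{S: forcing}
This section is devoted to the proof of Theorem \ref{T: forcing}. We fix a $\Delta$-function $f$ throughout.

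\subsection{The conditions}
Let $x$ be a real function on a set $D$ of ordinals. A point $\gamma\in D$ is a \emph{peak} of $x$ if
$$x(\gamma)\neq0\qquad\text{and}\qquad|x(\xi)|\leq2|x(\gamma)|\quad\text{for all }\xi\in D\text{ with }\xi>\gamma.$$
We write $\pk(x)$ for the set of peaks of $x$. Two properties are immediate:
\begin{enumerate}
\item[(P1)] if $D'\subseteq D$, then $\pk(x)\cap D'\subseteq\pk(x\res D')$;
\item[(P2)] if $x\neq0$ is bounded and $|x(\gamma)|\geq\frac12\|x\|$, then $\gamma\in\pk(x)$.
\end{enumerate}

Given finite sets $E\subseteq D\subseteq\omega_2$, we say that $E$ is \emph{closed in $D$} if $f\{\alpha,\beta\}\cap D\subseteq E$ for all distinct $\alpha,\beta\in E$. In that case, $E\cap D'$ is closed in $D'$ for every $D'\subseteq D$.

\begin{definition} A condition $p\in\PP$ consists of a finite set $D_p\subseteq\omega_2$ and of functions $x^p_\alpha\colon D_p\to\Q$ ($\alpha\in D_p$) subject to the following requirements, where $X^p_E$ denotes the real linear span of $\{x^p_\alpha\}_{\alpha\in E}$:
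\begin{enumerate}
\item[(C1)] $x^p_\alpha(\alpha)\neq0$, $x^p_\alpha(\gamma)=0$ for $\gamma>\alpha$, and $|x^p_\alpha(\gamma)|\leq1$ for $\gamma<\alpha$;
\item[(C2)] if $E$ is closed in $D_p$ and $x\in X^p_E$, then $\pk(x)\subseteq E$.
\end{enumerate}
We declare that $q\leq p$ if $D_p\subseteq D_q$, $x^q_\alpha\res D_p=x^p_\alpha$ for $\alpha\in D_p$, and
\begin{equation}\label{Eq: order}
\pk(x)\subseteq D_p\qquad\text{for every }x\in X^q_{D_p}.
\end{equation}
\end{definition}

The relation $\leq$ is transitive. Indeed, if $r\leq q\leq p$ and $x\in X^r_{D_p}$, then $\pk(x)\subseteq D_q$; as $x\res D_q\in X^q_{D_p}$, (P1) gives $\pk(x)\subseteq\pk(x\res D_q)\subseteq D_p$. Note that the empty condition belongs to $\PP$ and that only countably many conditions have a given domain $D_p$.

Our first lemma says that a new vector may be prescribed freely below the diagonal. The price is a large diagonal entry.

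\begin{lemma}\label{L: extension} Let $p\in\PP$, $\beta\in\omega_2\setminus D_p$, and $u\colon D_p\cap\beta\to[-1,1]\cap\Q$. Then there is $q\leq p$ such that $D_q=D_p\cup\{\beta\}$ and $x^q_\beta$ extends $u$.
\end{lemma}

\begin{proof} For a function $x$ on a finite set of ordinals, let $N_\gamma(x):=\max_{\xi>\gamma}|x(\xi)|$, where $\max\emptyset:=0$. We first find $\theta\in[0,1/2)$ such that
\begin{equation}\label{Eq: theta}
|y(\gamma)|\leq\theta N_\gamma(y)\qquad\text{whenever $E$ is closed in $D_p$, $\gamma\in D_p\setminus E$, and $y\in X^p_E$}.
\end{equation}
There are finitely many pairs $(E,\gamma)$, so it suffices to treat one of them. Let $V$ be the finite-dimensional space of restrictions of the elements of $X^p_E$ to $\{\xi\in D_p\colon\xi\geq\gamma\}$. By (C2), $\gamma$ is not a peak of any $y\in V$. Hence $N_\gamma(y)=0$ implies $y(\gamma)=0$, so that $N_\gamma$ is a norm on $V$; for the same reason, $|y(\gamma)|<1/2$ when $N_\gamma(y)=1$. The compactness of the unit sphere of $V$ now yields $\theta$.

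Choose a positive integer $d$ with $\theta+2/d<1/2$. For $\alpha\in D_p$, extend $x^p_\alpha$ by $x^q_\alpha(\beta):=0$. Let $x^q_\beta$ be equal to $u$ below $\beta$, to $d$ at $\beta$, and to $0$ above $\beta$. Then (C1) is clear, and so is \eqref{Eq: order}, because the elements of $X^q_{D_p}$ vanish at $\beta$.

To check (C2), let $E$ be closed in $D_q$, $x\in X^q_E$, and $\gamma\in D_q\setminus E$. Write $x=y+ax^q_\beta$, where $y\in X^q_{E\setminus\{\beta\}}$, and $a=0$ if $\beta\notin E$. It is enough to prove that
\begin{equation}\label{Eq: no peak}
|x(\gamma)|\leq(\theta+2/d)N_\gamma(x),
\end{equation}
for then $\gamma$ is not a peak of $x$. If $\gamma=\beta$, then $a=0$ and $x(\gamma)=0$. Otherwise, \eqref{Eq: theta} gives $|y(\gamma)|\leq\theta N_\gamma(y)$, since $E\setminus\{\beta\}$ is closed in $D_p$ and $y(\beta)=0$. If $\gamma>\beta$, then $x$ and $y$ agree from $\gamma$ onwards and \eqref{Eq: no peak} follows. If $\gamma<\beta$, then $|a|d=|x(\beta)|\leq N_\gamma(x)$. Moreover, $N_\gamma(y)\leq N_\gamma(x)+|a|$, as $y(\beta)=0$ and $|x-y|\leq|a|$ on $D_p$. Consequently,
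$$|x(\gamma)|\leq|y(\gamma)|+|a|\leq\theta N_\gamma(x)+2|a|\leq(\theta+2/d)N_\gamma(x),$$
as desired.
\end{proof}

\subsection{The countable chain condition}
\begin{lemma}\label{L: ccc} The forcing $\PP$ is ccc.
\end{lemma}

\begin{proof} Consider an uncountable set of conditions. Passing to an uncountable subset, we may assume that their domains are distinct and form a $\Delta$-system with root $R$, and that the rational matrix $(x^p_\alpha(\gamma))_{\alpha,\gamma\in R}$ does not depend on $p$. The union of the sets $f\{\alpha,\beta\}$, for distinct $\alpha,\beta\in R$, is countable, so it meets only countably many of the disjoint sets $D_p\setminus R$. Hence we may also assume that $R$ is closed in every $D_p$. Now select two of the conditions, $p_0$ and $p_1$, whose domains $D_0$ and $D_1$ satisfy ($\Delta$1)--($\Delta$3). We shall build a common extension $q$. We abbreviate $x^{p_i}_\alpha$ to $x^i_\alpha$ and $X^{p_i}_E$ to $X^i_E$.\smallskip

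The matrix $(x^i_\alpha(\gamma))_{\alpha,\gamma\in R}$ is triangular with non-zero diagonal, so the restriction map $X^i_R\to\R^R$ is a linear bijection. Its inverse $T_i\colon\R^R\to X^i_R$ maps rational-valued functions to rational-valued functions and has the following properties:
\begin{enumerate}
\item[(T1)] if $\alpha<\omega_2$ and $v$ vanishes outside $R\cap\alpha$, then $T_iv\in X^i_{R\cap\alpha}$;
\item[(T2)] $\|T_iv\|=\|v\|$;
\item[(T3)] $T_i(x^{1-i}_\tau\res R)=x^i_\tau$ for $\tau\in R$.
\end{enumerate}
Indeed, (T1) follows from triangularity and (T3) from the fact that the two matrices agree on $R\times R$. As for (T2), a non-zero element of $X^i_R$ attains its norm at a peak, by (P2), and its peaks belong to $R$, by (C2).

Set $D_q:=D_0\cup D_1$ and, for $i\in\{0,1\}$ and $\alpha\in D_i$, define $x^q_\alpha$ by
$$x^q_\alpha\res D_i:=x^i_\alpha,\qquad x^q_\alpha\res D_{1-i}:=T_{1-i}(x^i_\alpha\res R).$$
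The two formulas agree on $R$ and, by (T3), the definition does not depend on $i$ when $\alpha\in R$. For such $\alpha$, (C1) is inherited from $p_0$ and $p_1$. If $\alpha\in D_i\setminus R$, the function $x^i_\alpha\res R$ has norm at most $1$ and vanishes outside $R\cap\alpha$. Thus (T1) and (T2) give
\begin{equation}\label{Eq: other side}
x^q_\alpha\res D_{1-i}\in X^{1-i}_{R\cap\alpha}\qquad\text{and}\qquad\|x^q_\alpha\res D_{1-i}\|\leq1\qquad(\alpha\in D_i\setminus R).
\end{equation}
In particular, $x^q_\alpha$ vanishes above $\alpha$, and $q$ satisfies (C1).

If $x\in X^q_{D_i}$, then $x\res D_{1-i}\in X^{1-i}_R$. As $R$ is closed in $D_{1-i}$, (P1) and (C2) for $p_{1-i}$ imply that $\pk(x)\cap D_{1-i}\subseteq R$. Therefore,
\begin{equation}\label{Eq: one side}
\pk(x)\subseteq\pk(x\res D_i)\subseteq D_i\qquad(x\in X^q_{D_i}).
\end{equation}
This is \eqref{Eq: order} for $q$ and $p_i$, so it only remains to verify (C2) for $q$.\smallskip

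Let $E$ be closed in $D_q$ and $x\in X^q_E$. If $E\subseteq D_i$ for some $i$, then $E$ is closed in $D_i$, and $\pk(x)\subseteq E$ follows from \eqref{Eq: one side} and (C2) for $p_i$. Otherwise, we can define
$$\alpha:=\max(E\setminus D_1)\in D_0\setminus R,\qquad\beta:=\max(E\setminus D_0)\in D_1\setminus R.$$
Our assumptions are symmetric in $p_0$ and $p_1$, so we may suppose that $\alpha<\beta$. Put
$$E_0:=(E\cap D_0)\cup(R\cap\beta),\qquad E_1:=E\cap D_1.$$
The set $E_1$ is closed in $D_1$. Moreover, $R\cap\alpha\subseteq f\{\alpha,\beta\}$ by ($\Delta$1), whence $R\cap\alpha\subseteq E_1$.

\begin{claim}\label{Claim closed} The set $E_0$ is closed in $D_0$.
\end{claim}
\begin{proof}[Proof of Claim \ref{Claim closed}] Let $\xi,\tau\in E_0$ be distinct. If both are in $E$, then $f\{\xi,\tau\}\cap D_0\subseteq E\cap D_0$. So we may assume that $\tau\in R\cap\beta$. If $\xi\in R$, then $f\{\xi,\tau\}\cap D_0\subseteq R\cap\tau\subseteq R\cap\beta$, because $R$ is closed in $D_0$. If $\xi\notin R$, then $\xi\in E\cap(D_0\setminus R)$ and ($\Delta$2) gives $f\{\xi,\tau\}\subseteq f\{\xi,\beta\}$. Since $\xi,\beta\in E$, we conclude that $f\{\xi,\tau\}\cap D_0\subseteq E\cap D_0$.
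\end{proof}

By \eqref{Eq: other side} and the choice of $\alpha$ and $\beta$, we have $x^q_\xi\res D_0\in X^0_{R\cap\beta}$ for $\xi\in E\setminus D_0$, and $x^q_\xi\res D_1\in X^1_{R\cap\alpha}$ for $\xi\in E\setminus D_1$. Hence
$$x\res D_0\in X^0_{E_0}\qquad\text{and}\qquad x\res D_1\in X^1_{E_1}.$$
By (P1) and (C2) for $p_i$, it follows that $\pk(x)\cap D_i\subseteq E_i$, for $i=0,1$. Thus a peak of $x$ that lies in $D_1$ belongs to $E_1\subseteq E$, while a peak that lies in $D_q\setminus D_1=D_0\setminus R$ belongs to $E_0\setminus R\subseteq E$. So $q\in\PP$ and $q\leq p_0,p_1$.
\end{proof}

\subsection{The generic family}
\begin{proof}[Proof of Theorem \ref{T: forcing}] By Lemma \ref{L: extension}, the set $\{p\in\PP\colon\beta\in D_p\}$ is dense for every $\beta<\omega_2$; in particular, $|\PP|=\omega_2$. By Lemma \ref{L: ccc}, $\PP$ is ccc and so it preserves cardinals. Let $G$ be a generic filter and define
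$$x_\alpha:=\bigcup\{x^p_\alpha\colon p\in G,\ \alpha\in D_p\}\qquad(\alpha<\omega_2).$$
Each $x_\alpha$ is a function on $\omega_2$. By (C1), it is bounded and condition (a) of Definition \ref{D: admissible} holds.

Every finite subset of $\omega_2$ is contained in $D_p$, for some $p\in G$; we show that $D_p$ is as in (b). Let $x\in\spn\{x_\alpha\}_{\alpha\in D_p}$ and suppose that $|x(\gamma)|>\frac12\|x\|$. Then $\gamma\in\pk(x)$, by (P2). Pick $q\in G$ with $q\leq p$ and $\gamma\in D_q$. As $x\res D_q\in X^q_{D_p}$, (P1) and \eqref{Eq: order} yield $\gamma\in\pk(x\res D_q)\subseteq D_p$.

Lastly, let $\delta$, $E$, and $\sigma$ be as in (c); they belong to the ground model. Any condition has an extension $p$ with $E\subseteq D_p$. Choose $n<\omega$ with $\delta+n\notin D_p$ and apply Lemma \ref{L: extension} to $\beta:=\delta+n$ and to the function $u$ that equals $\sigma$ on $E$ and $0$ elsewhere. We obtain $q\leq p$ with $x^q_{\delta+n}\res E=\sigma$. Hence the conditions that force this instance of (c) are dense, and $G$ contains one of them.
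\end{proof}

\section{Non-existence results}\label{S: non-existence}
We now prove Theorem B; all the arguments in this section are in ZFC. The starting point is that an overcomplete set forces a separation property similar to Proposition \ref{P: space}(iii).

\begin{lemma}\label{L: detect} Let $X$ be a Banach space of uncountable density $\kappa$ with an overcomplete set, and let $W\subseteq X^*\setminus\{0\}$ satisfy $|W|<\kappa$. If $\kappa$ is regular, $W$ is detected by a singleton. If $\kappa$ is singular, $W$ is detected by a set of cardinality at most $\cf\kappa$.
\end{lemma}

\begin{proof} Let $S$ be overcomplete, so that $|S\cap\ker\p|<\kappa$ for $\p\in W$. If $\kappa$ is regular, these sets do not cover $S$ and we are done. If $\kappa$ is singular, let $(\kappa_j)_{j<\cf\kappa}$ be a cofinal sequence of cardinals below $\kappa$ and set $W_j:=\{\p\in W\colon|S\cap\ker\p|\leq\kappa_j\}$. Since $|W|\cdot\kappa_j<\kappa$, there is $y_j\in S$ on which no element of $W_j$ vanishes. As $W=\bigcup_jW_j$, the set $\{y_j\}_{j<\cf\kappa}$ detects $W$.
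\end{proof}

\subsection{Arbitrary Banach spaces}
The next proposition is the linear case of the known fact that compact spaces of character larger than $\cc$ contain convergent $\omega_1$-sequences (see \cite{JSz,JW}). We include its short derivation from Theorem \ref{T: JS}.

\begin{proposition}\label{P: null} If $\dens X>\cc$, there are non-zero functionals $(\p_\alpha)_{\alpha<\omega_1}$ such that the set $\{\alpha<\omega_1\colon\langle\p_\alpha,x\rangle\neq0\}$ is countable for every $x\in X$.
\end{proposition}

\begin{proof} If $B_{X^*}$ is not countably tight, it contains an injective sequence $(\psi_\alpha)_{\alpha<\omega_1}$ that converges to some $\psi$; we may assume that $\psi$ is not one of its terms. A convergent $\omega_1$-sequence of reals is eventually constant, so we can take $\p_\alpha:=\psi_\alpha-\psi$.

Suppose that $B_{X^*}$ is countably tight. We choose unit functionals $\p_\alpha$ and increasing sets $A_\alpha\subseteq X$ with $|A_\alpha|\leq\cc$, by induction on $\alpha<\omega_1$. At stage $\alpha$, the map $x\mapsto(\langle\p_\beta,x\rangle)_{\beta<\alpha}$ takes at most $\cc$ values. Let $A_\alpha\supseteq\bigcup_{\beta<\alpha}A_\beta$ be a set of cardinality at most $\cc$ on which all of them are attained. As $\dens X>\cc$, there is a unit functional $\p_\alpha\in A_\alpha^\perp$.

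If the conclusion fails, there are $x\in X$, $\e>0$, and an uncountable $I\subseteq\omega_1$ such that $|\langle\p_\beta,x\rangle|\geq\e$ for $\beta\in I$. By compactness, there exists
$$\psi\in\bigcap_{\alpha<\omega_1}\overline{\{\p_\beta\colon\beta\in I,\ \beta\geq\alpha\}}^{\,w^*}.$$
Then $|\langle\psi,x\rangle|\geq\e$ and $\psi$ vanishes on every $A_\alpha$. By countable tightness, $\psi$ is in the closure of $\{\p_\beta\}_{\beta<\alpha}$, for some $\alpha<\omega_1$. Pick $a\in A_\alpha$ with $\langle\p_\beta,x-a\rangle=0$ for all $\beta<\alpha$. Then $\langle\psi,x\rangle=\langle\psi,a\rangle=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B{\rm (i)}] Let $S$ be overcomplete and assume that $\kappa>\cc$. Take $(\p_\alpha)_{\alpha<\omega_1}$ as in Proposition \ref{P: null} and set
$$S_\alpha:=\{x\in S\colon\langle\p_\beta,x\rangle=0\text{ for all }\beta\geq\alpha\}\qquad(\alpha<\omega_1).$$
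These sets increase and cover $S$, and $|S_\alpha|<\kappa$ because $S_\alpha\subseteq\ker\p_\alpha$. Since $\kappa>\omega_1$, the non-decreasing sequence $(|S_\alpha|)_{\alpha<\omega_1}$ is cofinal in $\kappa$. Hence $\cf\kappa=\omega_1$ and $\kappa$ is singular.

Let $\mu<\kappa$ be an infinite cardinal. As $|X^*|\geq\dens X$, there is $Z\subseteq X^*$ with $|Z|=\mu$. By Lemma \ref{L: detect}, some set $A\subseteq X$ with $|A|\leq\omega_1$ detects $(Z-Z)\setminus\{0\}$. Thus the restriction map $Z\to\R^A$ is injective and $\mu\leq2^{\omega_1}$. Since $\kappa$ is a limit cardinal, $\kappa\leq2^{\omega_1}$. The inequality is strict, as $\cf(2^{\omega_1})>\omega_1$ by K\"onig's theorem.
\end{proof}

\subsection{Fragmentable dual balls}
In a fragmentable compact space there is a standard way to select a point from each closed set, by repeated slicing (see, \emph{e.g.}, \cite{GMS}). What we need is that the selected point stabilises along decreasing $\omega_1$-sequences.

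\begin{lemma}\label{L: selector} Let $K$ be a fragmentable compact space. One can assign a point $s(F)\in F$ to each non-empty closed set $F\subseteq K$ in such a way that $(s(F_i))_{i<\omega_1}$ is eventually constant, for every non-increasing sequence $(F_i)_{i<\omega_1}$ of non-empty closed sets.
\end{lemma}

\begin{proof} Let $\rho$ fragment $K$ and let $n\geq1$. By repeatedly removing small relatively open sets, and taking intersections at limit stages, we obtain a decreasing transfinite sequence $(K^n_\zeta)_\zeta$ of closed sets that starts with $K$, ends with $\emptyset$, and is such that each $K^n_\zeta\setminus K^n_{\zeta+1}$ has $\rho$-diameter less than $1/n$. By compactness, for every non-empty closed set $F$ there is a largest ordinal $\zeta=\zeta_n(F)$ with $F\cap K^n_\zeta\neq\emptyset$. Define
$$F^0:=F,\qquad F^n:=F^{n-1}\cap K^n_{\zeta_n(F^{n-1})}\quad(n\geq1).$$
These sets are closed, non-empty, and nested, and $F^n$ has $\rho$-diameter less than $1/n$. So their intersection consists of one point, which we call $s(F)$.

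Let $(F_i)_{i<\omega_1}$ be as in the statement. By induction on $n$, we find $i_n<\omega_1$ and closed sets $L_n$ such that $F^n_i=F_i\cap L_n$ for all $i\geq i_n$. Start with $i_0:=0$ and $L_0:=K$. Given $i_{n-1}$ and $L_{n-1}$, the ordinals $\zeta_n(F_i\cap L_{n-1})$, $i\geq i_{n-1}$, do not increase with $i$. Hence they have a constant value $\zeta$ from some $i_n\geq i_{n-1}$ onwards, and we set $L_n:=L_{n-1}\cap K^n_\zeta$. For $i\geq\sup_ni_n$ we then have $\{s(F_i)\}=F_i\cap\bigcap_nL_n$. These singletons are nested, so they coincide.
\end{proof}

\begin{proof}[Proof of Theorem B{\rm (ii)}] By part (i), $\kappa=\omega_2$ implies $\kappa\leq\cc$, so it suffices to show that $\kappa\leq\omega_2$. Suppose that $\kappa\geq\omega_3$. Let $\nu:=\omega_1$ if $\kappa$ is regular, and $\nu:=\max\{\omega_1,\cf\kappa\}$ if $\kappa$ is singular. In both cases $\nu^+<\kappa$ and, by Lemma \ref{L: detect}, every set of at most $\nu^+$ non-zero functionals is detected by a set of cardinality at most $\nu$.

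By Riesz' lemma, there are vectors $(z_\xi)_{\xi<\nu^+}$ in $X$ at mutual distances at least $3$. Consider the weak$^*$ compact sets
$$C_\xi:=\{\p\in B_{X^*}\colon\langle\p,z_\xi\rangle\geq1\}\qquad(\xi<\nu^+),$$
none of which contains $0$, and let $s$ be given by Lemma \ref{L: selector} for $K=B_{X^*}$. We build a non-decreasing sequence $(A_i)_{i<\omega_1}$ of subsets of $X$ of cardinality at most $\nu$. Let $A_0:=\emptyset$ and take unions at limit stages. Given $A_i$, the set
$$W_i:=\{s(C_\xi\cap A_i^\perp)\colon\xi<\nu^+,\ C_\xi\cap A_i^\perp\neq\emptyset\}$$
consists of at most $\nu^+$ non-zero functionals, so we can choose $A_{i+1}\supseteq A_i$ that detects it.

The space $Y:=\overline{\spn}\bigcup_{i<\omega_1}A_i$ has density at most $\nu$. Hence $\dist(z_\xi,Y)\geq1$ for some $\xi<\nu^+$; otherwise, $Y$ would contain $\nu^+$ points at mutual distances at least $1$. For this $\xi$, the Hahn--Banach theorem gives $C_\xi\cap Y^\perp\neq\emptyset$. Therefore, the sets $F_i:=C_\xi\cap A_i^\perp$ ($i<\omega_1$) form a non-increasing sequence of non-empty closed sets. By Lemma \ref{L: selector}, there is $i<\omega_1$ with $s(F_i)=s(F_{i+1})$. This functional belongs to $W_i\cap A_{i+1}^\perp$, which contradicts the choice of $A_{i+1}$.
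\end{proof}

An Asplund space has the same density as its dual. So Theorem B(ii), combined with Klee's theorem and with the existence, under CH, of overcomplete sets whenever $\dens X=\dens X^*=\omega_1$ (\cite[Corollary 3.2]{RS}), gives a characterisation. By Theorem A, it is not provable in ZFC.

\begin{corollary}[CH] An infinite-dimensional Asplund space contains an overcomplete set if and only if its density is at most $\omega_1$.
\end{corollary}

\end{document}
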